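\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\EE}{\mathrm{E}}
\newcommand{\kk}{\mathrm{k}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Wg}{\mathrm{Wg}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\MCG}{\mathrm{MCG}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\chm}{\chi_{\max}}
\newcommand{\eu}{\chi^{(2)}}

\begin{document}
\allowdisplaybreaks
\title[Fluctuations of surface group representations]
{Connected Surfaces and Fluctuations of Random Unitary
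Representations of Surface Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the traces of a random $\SU(N)$ representation of a closed
surface group of genus $g\geq2$, distributed according to the
Atiyah--Bott--Goldman measure. The joint cumulant of the traces of
several loops is shown to be $O(N^\chi)$, where $\chi$ is the largest
Euler characteristic of a connected surface spanning the loops. The
same holds for the Yang--Mills measure. For the Atiyah--Bott--Goldman
measure we also identify the terms of the large $N$ expansion down to
order $N^{2-2g}$. It follows that (i) the expected trace of $\gamma$
is $O(N^{1-2\cl(\gamma)})$, where $\cl$ is commutator length, as
conjectured by Magee; (ii) the central limit theorem of Diaconis and
Shahshahani holds for surface groups.
\end{abstract}
\maketitle

\section{Introduction}

By a theorem of Diaconis and Shahshahani \cite{DS}, the traces of the
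powers of a large Haar unitary matrix are asymptotically independent
Gaussians. Mingo, \'Sniady and Speicher \cite{MSS}, and independently
R\u{a}dulescu \cite{Rad}, extended this to words in several Haar
unitaries, that is, to random representations of a free group. The
key idea of \cite{MSS} is to expand the Weingarten function in its
relative cumulants. A cumulant of traces then becomes a sum over
connected configurations, and connectedness limits the order in $N$
of every term.

We will carry this idea over to the fundamental group
\[
\Gamma=\langle a_1,b_1,\dots,a_g,b_g\mid
[a_1,b_1]\cdots[a_g,b_g]\rangle
\]
of a closed oriented surface $\Sigma$ of genus $g\geq2$. The
conjugacy classes of homomorphisms $\phi:\Gamma\to\SU(N)$ carry a
canonical probability measure, the normalized symplectic volume of
Atiyah--Bott and Goldman \cite{AB,Go}. Magee proved that
$\EE(\Tr\,\phi(\gamma))$ has an asymptotic expansion in $1/N$
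\cite{M1}, and that it stays bounded if $\gamma\neq1$ \cite{M2}. In
\cite[\S1.2]{M2} he conjectured that it decays at a rate given by the
commutator length of $\gamma$, and asked for the meaning of the
coefficients. For free groups both points had been settled by Magee
and Puder \cite{MP1}. Dahlqvist \cite{Da2} has recently extended
Magee's method to second moments and to the Yang--Mills measure, and
so proved the convergence in probability of normalized traces
conjectured in \cite{DL}. As far as we know, these are the best
results to date, and the limit law of the unnormalized traces has not
been determined. For symmetric groups in place of $\SU(N)$, see
\cite{MP2,Mao}.

For $\gamma_1,\dots,\gamma_r\in\Gamma$, let $\chm$ be the largest
Euler characteristic of a connected oriented surface with $r$ boundary
circles which maps to $\Sigma$ with boundary
$\gamma_1,\dots,\gamma_r$. Our main result, Theorem \ref{main}, is an
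asymptotic expansion of the classical cumulants,
\begin{equation}\label{intro}
\kk_r\big(\Tr\,\phi(\gamma_1),\dots,\Tr\,\phi(\gamma_r)\big)
\sim N^{\chm}\big(c_0+c_1N^{-2}+c_2N^{-4}+\cdots\big).
\end{equation}
It holds also for Wilson loops under the $\SU(N)$ Yang--Mills measure
on $\Sigma$. For the Atiyah--Bott--Goldman measure, Theorem
\ref{coefficients} expresses the coefficient of each power $N^\chi$
with $\chi\geq2-2g$ by $L^2$-Euler characteristics of subgroups of
mapping class groups. We single out two consequences.

\smallskip
\noindent\P\ Magee's conjecture is true. If $\cl(\gamma)$ is the least
number of commutators in $\Gamma$ whose product is $\gamma$, then
\[
\EE\big(\Tr\,\phi(\gamma)\big)=O\big(N^{1-2\cl(\gamma)}\big).
\]
When $\cl(\gamma)=1$, the coefficient of $1/N$ counts the inequivalent
ways of writing $\gamma$ as a commutator.

\smallskip
\noindent\P\ The theorem of Diaconis and Shahshahani holds for
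$\Gamma$. Let $\delta$ run through the non-trivial elements which are
not proper powers, up to conjugation and inversion, and let $k\geq1$.
Then the variables $\Tr\,\phi(\delta^k)/\sqrt k$ converge to
independent standard complex Gaussians. Under the Yang--Mills measure
the fluctuations of Wilson loops are Gaussian as well.

\smallskip
The proofs in \cite{M2,Da2} treat one character of $\SU(N)$ at a time
and rely on Dehn's algorithm. We instead sum over all characters of a
given size and then pass to cumulants. The relation of $\Gamma$ now
contributes discs and tubes, which are glued to the connected
configurations of \cite{MSS}, and no combinatorics of words is needed.
To find the coefficients we lift the resulting surfaces to open
coverings of $\Sigma$, where the sum terminates.

Several tools are borrowed. The expression of characters as Wick
products of traces is implicit in the work of Gross and Taylor
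\cite{GT}, where the tubes also originate, and is proved in
\cite{Da2}. Truncations of the character expansion were obtained in
\cite{M1} and, by means of \cite{Le2}, in \cite{Da2}. They rest on
estimates from \cite{GLM}. We include short proofs of the versions
that we use.

Section 2 collects these tools and defines the random
representations. Section 3 proves the expansion \eqref{intro}, Magee's
conjecture, and the Gaussian nature of the fluctuations. Section 4
identifies the coefficients, and with them the limiting covariance.

\section{Preliminaries}

\subsection{Partitions and cumulants}

We put $[n]=\{1,\dots,n\}$. The partitions of a finite set $I$ form a
lattice $\cP(I)$ with join $\vee$, whose largest element we denote by
$1$. The symbol $\#$ counts the blocks of a partition or the cycles of
a permutation. For a permutation $\pi$ we write $A\geq\pi$ if the
blocks of $A$ are $\pi$-invariant.

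For random variables $Y_1,\dots,Y_r$ and $I\subset[r]$ put
$Y_I=\prod_{i\in I}Y_i$. The joint cumulants $\kk_V$ of the
subfamilies $(Y_i)_{i\in V}$ are determined by
\begin{equation}\label{moments}
\EE(Y_I)=\sum_{B\in\cP(I)}\prod_{V\in B}\kk_V .
\end{equation}
Equivalently, take commuting variables $u_1,\dots,u_r$ with $u_i^2=0$.
Then $\kk_r(Y_1,\dots,Y_r)$ is the coefficient of $u_1\cdots u_r$ in
$\log\sum_Iu_I\EE(Y_I)$. This coefficient does not change if $\EE$ is
multiplied by a non-zero constant.

\begin{notation}
Let $\cC$ be the algebra of sequences, defined for large $N$, which
have an asymptotic expansion $c_0+c_1N^{-2}+c_2N^{-4}+\cdots$. By
$N^{-\infty}\cC$ we mean the sequences which are $O(N^{-K})$ for every
$K$.
\end{notation}

If a sequence lies within $O(N^{-K})$ of an element of $N^\chi\cC$ for
every $K$, then it belongs to $N^\chi\cC$. Throughout, implied
constants may depend on all data which are kept fixed as $N\to\infty$.

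\subsection{Spanning surfaces}\label{surfaces}

Let $X$ be a connected graph or a connected aspherical $2$-complex,
and let $\ell=(\ell_1,\dots,\ell_r)$ be loops $S^1\to X$. A
\emph{spanning surface} of $\ell$ is a map $f:S\to X$, where $S$ is a
compact \emph{connected} oriented surface with $r$ numbered and
positively parametrized boundary circles, and $f$ restricts to
$\ell_i$ on the $i$th circle. We denote the base point of this circle
by $o_i$.

Two spanning surfaces are \emph{equivalent} if they differ by a
homeomorphism respecting the boundary parametrizations and a homotopy
relative to the boundary. Let $\cS(X;\ell)$ be the set of equivalence
classes. Since $X$ is aspherical, the relative homotopy class of $f$
is determined by its effect on homotopy classes of paths between the
base points.

\begin{notation}
If $\ell_1,\dots,\ell_r$ represent $\gamma_1,\dots,\gamma_r\in\Gamma$,
we put
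\[
\chm(\gamma_1,\dots,\gamma_r)=
\max\{\chi(S)\mid [f:S\to\Sigma]\in\cS(\Sigma;\ell)\},
\]
with the value $-\infty$ if there is no spanning surface.
\end{notation}

A spanning surface of genus $h$ has $\chi(S)=2-2h-r$. Hence
$\chm\leq2-r$, and $N^{\chi(S)}\cC\subset N^{\chm}\cC$ for every
spanning surface. A single loop has a spanning surface of genus $h$
exactly when it is a product of $h$ commutators, so
\begin{equation}\label{cl}
\chm(\gamma)=1-2\cl(\gamma).
\end{equation}

\begin{lemma}\label{annuli}
Let $X$ be a graph or $\Sigma$. Suppose that $\ell_1$ represents
$\delta^k$, where $k\geq1$ and $\delta\neq1$ is not a proper power. If
$\ell_2$ is freely homotopic to the inverse of $\ell_1$, then
$\cS(X;\ell_1,\ell_2)$ contains exactly $k$ classes of annuli.
Otherwise it contains none.
\end{lemma}

\begin{proof}
An annulus is a free homotopy from $\ell_1$ to the inverse of
$\ell_2$. Its relative homotopy class is given by the image of a fixed
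arc from $o_1$ to $o_2$. If there is an annulus, the possible images
form a coset of the centralizer of $\delta^k$, which is
$\langle\delta\rangle$. The mapping class group of the annulus is
generated by a Dehn twist, and this multiplies the image of the arc by
$\delta^{\pm k}$.
\end{proof}

\subsection{Relative cumulants of the Weingarten function}

A polynomial of degree less than $N$ in the entries of $U$ and $U^*$
has the same Haar integral over $\SU(N)$ as over $\mathrm U(N)$, as
one sees from the action of the centres. For fixed words and large $N$
we therefore need not distinguish between the two groups.

Let $U$ be a Haar unitary and $\epsilon:[n]\to\{-1,1\}$. For $N\geq n$
the Weingarten formula reads \cite[Lemma 3.2]{MSS}
\begin{equation}\label{weingarten}
\EE\prod_{i=1}^n(U^{\epsilon_i})_{s_i,t_i}
=\sum_{\substack{\pi\in S_n\\ \epsilon\circ\pi=-\epsilon}}
\Wg(\pi)\prod_{i=1}^n\delta_{s_i,t_{\pi(i)}}.
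\end{equation}
Here $\Wg(\pi)$ stands for the Weingarten function of the restriction
of $\pi^2$ to $\epsilon^{-1}(1)$. It is a rational function of $N$,
which is even or odd according to the parity of $\#\pi$. Its
\emph{relative cumulants} $C(\pi)$ are defined recursively by
\begin{equation}\label{relative}
\Wg(\pi)=\sum_{A\geq\pi}\ \prod_{V\in A}C(\pi|_V).
\end{equation}
Collins \cite[Cor.~2.9]{Col} proved that $C(\pi)=O(N^{2-\#\pi-n})$;
see also \cite[Remark 3.9]{MSS}. As $n$ is even, this and the parity
give
\begin{equation}\label{collins}
C(\pi)\in N^{2-\#\pi-n}\,\cC .
\end{equation}

\subsection{Characters of $\SU(N)$}

The irreducible representations of $\SU(N)$ are indexed by integer
sequences $\lambda=(\lambda_1\geq\dots\geq\lambda_N)$ modulo constant
sequences. We write $\lambda(U)$ for the representing unitary matrix
and $s_\lambda(U)$ for its trace. With $y_j=\lambda_j-\lambda_{j+1}$
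and $j^*=\min(j,N-j)$, the \emph{size} of $\lambda$ is
\[
|\lambda|=\sum_{j=1}^{N-1}j^*y_j=\min_{c\in\ZZ}\sum_i|\lambda_i-c|.
\]
By Pieri's rule, tensoring with the standard representation or its
dual changes the size by at most one. For $N>2d$ the representations
of size $d$ are the sequences
$(\mu_1,\mu_2,\dots,0,\dots,0,\dots,-\nu_2,-\nu_1)$, one for each pair
of Young diagrams $\mu,\nu$ with $d$ boxes in total.

The delta function at the identity has the Fourier series
$\sum_{d\geq0}K_d$, where
\[
K_d(U)=\sum_{|\lambda|=d}\dim\lambda\cdot s_\lambda(U).
\]

\begin{notation}
For $\jj=(j_1,\dots,j_n)\in(\ZZ\setminus\{0\})^n$ put
$|\jj|=\sum|j_i|$. A pair $\{i,k\}\subset[n]$ is \emph{opposite} if
$j_i=-j_k$. A \emph{matching} of $\jj$ is a partition $M$ of $[n]$
into singletons and opposite pairs. We write $\sigma(M)$ for the
number of singletons, and put
\[
\omega(M)=\prod_{\text{pairs }\{i,k\}\in M}(-|j_i|),\qquad
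H_\jj(U)=\sum_{M}\omega(M)\prod_{\{i\}\in M}\Tr(U^{j_i}).
\]
In particular, $H_\jj(1)=\sum_M\omega(M)N^{\sigma(M)}$.
\end{notation}

\begin{lemma}\label{wick}
For $N>2d$ we have
\[
K_d(U)=\sum_{n\geq0}\ \sum_{|\jj|=d}
\frac{H_\jj(1)\,H_\jj(U)}{n!\,|j_1\cdots j_n|}.
\]
Moreover, $\sum_{|\lambda|=d}(\dim\lambda)^{-2}=O(N^{-2d})$.
\end{lemma}

\begin{proof}
If $\lambda$ corresponds to $(\mu,\nu)$, Koike's formula \cite{Ko}
expresses its character by skew Schur functions:
\[
s_\lambda(U)=\sum_\eta(-1)^{|\eta|}s_{\mu/\eta}(U)\,
s_{\nu/\eta'}(U^{-1}).
\]
Here $\eta$ runs over Young diagrams, $|\eta|$ is the number of boxes,
and $\eta'$ is the transpose. Regard symmetric functions of $U$ as
polynomials in the power sums $p_1,p_2,\dots$, and those of $U^{-1}$
as polynomials in $p_{-1},p_{-2},\dots$. The dual Cauchy identity says
that
\[
\sum_\eta(-1)^{|\eta|}s_\eta\otimes s_{\eta'}
=\exp\Big(-\sum_{j\geq1}p_jp_{-j}/j\Big).
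\]
Skewing is adjoint to multiplication, and the adjoint of
multiplication by $p_j$ is $|j|\,\partial/\partial p_j$. Hence
\begin{equation}\label{koike}
s_\lambda=e^{-\mathcal D}(s_\mu\otimes s_\nu),\qquad
\mathcal D=\sum_{j\geq1}j\,
\frac{\partial^2}{\partial p_j\,\partial p_{-j}},
\end{equation}
evaluated at $p_j=\Tr(U^j)$. Note also that
$e^{-\mathcal D}(p_{j_1}\cdots p_{j_n})=H_\jj$.

The Cauchy identity, for two sets of variables $p$ and $p'$, gives
\[
\sum_{|\mu|+|\nu|=d}(s_\mu\otimes s_\nu)(p)\,(s_\mu\otimes s_\nu)(p')
=\sum_n\frac1{n!}\sum_{|\jj|=d}\ \prod_{i=1}^n
\frac{p_{j_i}p'_{j_i}}{|j_i|}.
\]
Apply $e^{-\mathcal D}$ in both sets of variables and evaluate at $U$
and at $1$. This proves the first claim. Setting all $p_j=N$ in
\eqref{koike} shows that $\dim\lambda$ is a polynomial in $N$ of
degree $d$. Its leading coefficient is the coefficient of
$p_1^{|\mu|}p_{-1}^{|\nu|}$ in $s_\mu\otimes s_\nu$, which is
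positive. This proves the second claim.
\end{proof}

The next estimate follows the method of \cite{GLM}.

\begin{lemma}\label{zeta}
For every $K$ there is a $T$ such that
\[
\sum_{|\lambda|>T}(\dim\lambda)^{-2}=O(N^{-K}).
\]
\end{lemma}

\begin{proof}
Weyl's dimension formula and the inequality between arithmetic and
geometric means give
\[
\dim\lambda=\prod_{i<k}\Big(1+\frac{y_i+\dots+y_{k-1}}{k-i}\Big)
\geq\prod_j(1+y_j)^{v_j},\quad v_j=\sum_{i\leq j<k}\frac1{k-i}.
\]
We have $v_j=v_{N-j}$ and $v_j\geq j^*\log(N/j^*)\geq j^*\log2$. The
function $x\log(N/x)$ is concave. So for fixed $J$ and large $N$ we
have $v_j\geq J\log(N/J)$ whenever $j^*\geq J$. In particular
$v_j\geq\log N\geq2$ for all $j$, and
\[
\sum_\lambda(\dim\lambda)^{-1}\leq\prod_j\sum_{y\geq0}(1+y)^{-v_j}
\leq\prod_j\big(1+3\cdot2^{-v_j}\big)=O(1).
\]

Let $|\lambda|>T$. If $y_j\geq1$ for some $j$ with $j^*\geq J$, then
$\dim\lambda\geq(N/J)^{J\log2}$. If not, then some $y_j\geq T/J^2$,
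and $\dim\lambda\geq N^{\log(1+T/J^2)}$. Choosing first $J$ and then
$T$, we obtain $\dim\lambda\geq N^K$ in both cases for large $N$.
Together with the last display this proves the lemma.
\end{proof}

By a \emph{monomial} we mean a product of matrix entries and their
complex conjugates.

\begin{lemma}\label{commutator}
Let $F,F'$ be monomials on $\SU(N)$ of degrees $p,p'$. For every
$\lambda$ we have, in operator norm,
\[
\Big\|\iint F(a)F'(b)\,\lambda(aba^{-1}b^{-1})\,da\,db\Big\|
\leq N^{p+p'}(\dim\lambda)^{-2}.
\]
\end{lemma}

\begin{proof}
The monomial $F$ is a matrix entry of a unitary representation $\xi$
of dimension $N^p$. So $F(a)\lambda(a)$ is a block of the matrix
$(\xi\otimes\lambda)(a)$. By counting dimensions, $\lambda$ occurs at
most $N^p$ times in $\xi\otimes\lambda$. The other constituents
integrate to zero against the entries of $\lambda(a^{-1})$. We may
therefore replace $F(a)\lambda(a)$ by a sum of at most $N^p$ terms
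$P\lambda(a)Q$, with constant matrices $P,Q$ of norm at most one.
Likewise we replace $F'(b)\lambda(b)$ by at most $N^{p'}$ terms
$P'\lambda(b)Q'$. Schur orthogonality, used twice, gives
\begin{multline*}
\iint P\lambda(a)QP'\lambda(b)Q'\lambda(a^{-1})\lambda(b^{-1})\,da\,db\\
=\frac{P}{\dim\lambda}\int\Tr\big(Q'QP'\lambda(b)\big)\lambda(b^{-1})\,db
=\frac{PQ'QP'}{(\dim\lambda)^2},
\end{multline*}
and the lemma follows.
\end{proof}

\subsection{Random representations of surface groups}\label{model}

We treat the Atiyah--Bott--Goldman and the Yang--Mills measures
together. Let $\Delta$ be the Laplacian of $\SU(N)$ for the inner
product $N\Tr(AB^*)$ on the Lie algebra. Let $q_s$ be the heat kernel,
so that $\partial_sq_s=\frac12\Delta q_s$.

\begin{definition}
A sequence of random matrices $x\in\SU(N)$ is \emph{regular} if its
law is invariant under conjugation and
\[
\kk_n\big(\Tr(x^{j_1}),\dots,\Tr(x^{j_n})\big)\in N^{2-n}\,\cC
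\]
for all $n\geq1$ and all integers $j_1,\dots,j_n$.
\end{definition}

For $\mathrm U(N)$ the following fact can be found in \cite{Da1}.

\begin{lemma}\label{heat}
For fixed $s>0$, a matrix with density $q_s$ is regular.
\end{lemma}

\begin{proof}
Put $p_j=\Tr(x^j)$, so that $p_0=N$. An orthonormal basis $(E_i)$ of
the Lie algebra satisfies
$\sum E_i\otimes E_i=-N^{-1}\mathrm{flip}+N^{-2}$. This gives
\begin{align*}
\Delta p_{\pm j}&=-\frac jN\sum_{i=0}^{j-1}p_{\pm i}\,p_{\pm(j-i)}
+\frac{j^2}{N^2}\,p_{\pm j}&&(j>0),\\
\nabla p_j\cdot\nabla p_k&=-\frac{jk}N\,p_{j+k}+\frac{jk}{N^2}\,p_jp_k
&&(j,k\in\ZZ).
\end{align*}
Differentiating $\log\EE\exp(\sum u_ip_{j_i})$ in $s$, we find
\[
\partial_s\kk_n(p_{j_1},\dots,p_{j_n})
=\frac12\sum_i\kk_n(\Delta p_{j_i},\dots)
+\sum_{i<k}\kk_{n-1}(\nabla p_{j_i}\cdot\nabla p_{j_k},\dots),
\]
where the dots on the right stand for the remaining arguments. We
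expand products by the rule
$\kk(YY',I)=\kk(Y,Y',I)+\sum_{J\subset I}\kk(Y,J)\kk(Y',I\setminus J)$,
in which $I$ is the list of remaining arguments.

In terms of $\varphi_n=N^{n-2}\kk_n$, the derivative
$\partial_s\varphi_n$ is then a linear combination, with coefficients
independent of $N$ and $s$, of terms of the form
\[
\varphi_n,\quad N^{-2}\varphi_n,\quad N^{-2}\varphi_{n+1},\quad
\varphi_{n-1},\quad \varphi_{n'}\varphi_{n''}.
\]
The first four have degree $|\jj|$ at most that of the left side, and
both factors of the last have smaller degree. So the finitely many
$\varphi_n$ of a given degree solve a linear differential system,
whose coefficients are polynomials in $N^{-2}$ and whose source
involves lower degrees only. The initial values are $\varphi_1=1$ and
$\varphi_n=0$ for $n\geq2$. By induction on the degree, all
$\varphi_n$ are entire functions of $(s,N^{-2})$.
\end{proof}

Fix $m\geq0$. Let $a_1,b_1,\dots,a_g,b_g$ be Haar distributed on
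$\SU(N)$, let $x_1,\dots,x_m$ be regular, and let all of them be
independent. We denote expectations and cumulants for this law by
$\EE^0$ and $\kk^0$. Put
\[
R=[a_1,b_1]\cdots[a_g,b_g]\,x_1\cdots x_m .
\]
We condition on $R=1$ by setting, for polynomials $F$ in the entries
and their conjugates,
\begin{equation}\label{conditioned}
\EE(F)=\lim_{s\to0}\frac{\EE^0\big(F\,q_s(R)\big)}
{\EE^0\big(q_s(R)\big)}.
\end{equation}
From now on $\EE$ and $\kk$ refer to this conditioned law.

To see that the limit exists, let $F$ be a monomial of degree $L$. We
apply Lemma \ref{commutator} to each of the $g$ commutators and bound
the factor containing the $x_j$ by one. Taking the trace gives
\begin{equation}\label{tail}
\dim\lambda\cdot\big|\EE^0\big(F\,s_\lambda(R)\big)\big|
\leq N^L(\dim\lambda)^{2-2g}\leq N^L(\dim\lambda)^{-2}.
\end{equation}
Now $q_s=\sum_\lambda e^{-sc_\lambda}\dim\lambda\cdot s_\lambda$ with
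$c_\lambda\geq0$. For large $N$, Lemma \ref{zeta} and dominated
convergence yield
\begin{equation}\label{series}
\EE(F)=\frac{\sum_{d\geq0}\EE^0\big(F\,K_d(R)\big)}
{\sum_{d\geq0}\EE^0\big(K_d(R)\big)}.
\end{equation}
The denominator tends to $1$ by Lemmas \ref{wick} and \ref{zeta}.
Polynomials are dense in the continuous functions, so
\eqref{conditioned} defines a probability measure. There are two main
examples.

1) For $m=0$, a theorem of Sengupta \cite[Theorem 1]{Se} states that
on continuous conjugation invariant functions \eqref{conditioned} is
the expectation for the Atiyah--Bott--Goldman measure. This is also
the starting point of \cite{M1}.

2) Consider a graph in $\Sigma$ whose faces are discs, of areas
$s_1,\dots,s_m>0$. The \emph{Yang--Mills measure} assigns to the edges
matrices in $\SU(N)$ with joint density proportional to
$\prod_jq_{s_j}(h_j)$, where $h_j$ is the holonomy around the $j$th
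face. The fundamental group of the graph has generators $a_i,b_i,x_j$
with the single relation $R=1$, where the $x_j$ are conjugates of the
face boundaries, suitably numbered and oriented
\cite[\S2.4]{Le1}. Give $x_j$ the density $q_{s_j}$, as Lemma
\ref{heat} allows, and integrate first over $x_m$ in
\eqref{conditioned}. This shows that \eqref{conditioned} is the
Yang--Mills law of the holonomies of these generators.

For a word $w$ in the letters $a_i,b_i,x_j$ and their inverses, we
write $\bar w\in\Gamma$ for its image under $x_j\mapsto1$. In both
examples $\bar w$ is the homotopy class of the loop $w$ in $\Sigma$.
Words need not be reduced, and we always take them to be non-empty.

\section{Genus expansion for cumulants of traces}

We start with the unconditioned law. Formula \eqref{mss} below is that
of \cite[Theorem 3.10]{MSS}, written for several unitaries. There the
order of its terms is bounded by a triangle inequality, which in our
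language says that $\chi(S)\leq2-r$. We need to keep the surface $S$
itself and, as in \cite{MP1}, a map defined on it.

\begin{lemma}\label{free}
For all words $w_1,\dots,w_r$ we have
\[
\kk^0_r\big(\Tr(w_1),\dots,\Tr(w_r)\big)
\in N^{\chm(\bar w_1,\dots,\bar w_r)}\,\cC .
\]
\end{lemma}

\begin{proof}
Replace each letter $x_j^{\pm1}$ by $v_jx_j^{\pm1}v_j^{-1}$, with new
independent Haar unitaries $v_j$. This does not change the joint law.
Written one after the other, the words take the form
\[
D_1U_1^{\epsilon_1}\cdots D_nU_n^{\epsilon_n}.
\]
Here each $U_i$ is one of the letters $a_k,b_k,v_j$. We have
$D_i=x_j^{\pm1}$ if $U_i^{\epsilon_i}=v_j^{-1}$, and $D_i=1$ otherwise.
Let $\tau\in S_n$ be the permutation whose $r$ cycles run through the
positions of the $r$ words.

We apply \eqref{weingarten} to each Haar letter. This gives a sum over
those $\pi\in S_n$ which preserve the letter $U_i$ and reverse the
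sign $\epsilon_i$. Summing over the matrix indices produces one trace
of a product of $D$'s for each cycle of $\tau\pi$. By
\eqref{relative} and \eqref{moments},
\[
\EE^0\prod_{i=1}^r\Tr(w_i)=\sum_{\pi,A,B}\
\prod_{V\in A}C(\pi|_V)\prod_{V\in B}\kk^0_{\tau\pi|_V}(D).
\]
The sum is over $A\geq\pi$ and $B\geq\tau\pi$, where each block of $A$
involves a single Haar letter. The last factor is the joint cumulant
of the traces belonging to the cycles of $\tau\pi|_V$.

The blocks of $A\vee B$ are invariant under $\pi$ and $\tau\pi$, so
they are unions of cycles of $\tau$. Each summand factorizes over
these blocks. The same formula holds for every subfamily of the words,
and comparison with \eqref{moments} gives
\begin{equation}\label{mss}
\kk^0_r\big(\Tr(w_1),\dots,\Tr(w_r)\big)
=\sum_{\substack{\pi,A,B\\A\vee B=1}}\
\prod_{V\in A}C(\pi|_V)\prod_{V\in B}\kk^0_{\tau\pi|_V}(D).
\end{equation}

If position $i$ carries $v_j^{-1}$, then $\pi(i)$ carries $v_j$, and
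$\tau\pi(i)$ carries $v_j^{-1}$ again. So each trace of $D$'s is
either $N$ or the trace of a power of a single $x_j$. By regularity
and independence, a cumulant of $k$ such traces lies in $N^{2-k}\cC$.
With \eqref{collins} it follows that a term of \eqref{mss} lies in
$N^\chi\cC$, where
\begin{equation}\label{exponent}
\chi=-n+\sum_{V\in A}\big(2-\#(\pi|_V)\big)
+\sum_{V\in B}\big(2-\#(\tau\pi|_V)\big).
\end{equation}

It remains to find a spanning surface with this Euler characteristic.
Divide $r$ circles into arcs $d_i,e_i$ ($i\in[n]$), so that $d_i$ is
followed by $e_i$, and $e_i$ by $d_{\tau(i)}$. Add a chord $h_i$ from
the start of $e_i$ to the end of $e_{\pi(i)}$. The resulting graph has
$2n$ vertices and $3n$ edges. The cycles of $\pi$ and of $\tau\pi$
give, respectively, the circuits
\[
e_i\,h_{\pi^{-1}(i)}^{-1}\,e_{\pi^{-1}(i)}\cdots
\qquad\text{and}\qquad
d_i\,h_i\,d_{\tau\pi(i)}\cdots .
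\]
For each block of $A$, and for each block of $B$, attach one sphere
with holes along the circuits of that block. The circuits use each arc
once, in the positive direction, and each chord once in each
direction. At each vertex two corners meet along the chord. So we
obtain an oriented surface $S$ bounded by the $r$ circles. Its Euler
characteristic is \eqref{exponent}, and it is connected because
$A\vee B=1$.

Map $e_i$ to the loop $U_i^{\epsilon_i}$ in $\Sigma$, reading $v_j$ as
the constant loop. Map the arcs $d_i$, the chords, and the pieces
attached for $B$ to the base point. Along a circuit of $\pi$ one
letter alternates with its inverse, so the circuit is mapped to a
contractible loop. The map therefore extends over the pieces attached
for $A$, and $S$ spans loops representing $\bar w_1,\dots,\bar w_r$.
\end{proof}

We now impose the relation. It is convenient to mark the size of a
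representation by a formal variable $t$.

\begin{notation}\label{kappa}
Fix words $w_1,\dots,w_r$ and put $Y_i=\Tr(w_i)$. Let
\[
Z(u,t)=\sum_{I\subset[r]}\sum_{d\geq0}u_I\,t^d\,
\EE^0\big(Y_I\,K_d(R)\big).
\]
This formal series has constant term $1$. We denote by $\kappa_d$ the
coefficient of $u_1\cdots u_r\,t^d$ in $\log Z(u,t)$.
\end{notation}

\begin{proposition}\label{truncation}
For every $K$ and all sufficiently large $T$,
\[
\kk_r(Y_1,\dots,Y_r)=\sum_{d=0}^T\kappa_d+O(N^{-K}).
\]
\end{proposition}

\begin{proof}
If $w_i$ has length $L_i$, then $Y_i$ is a sum of $N^{L_i}$ monomials
of degree $L_i$. Both $\kk_r$ and $\kappa_d$ are multilinear and $K$
is arbitrary, so we may replace $Y_i$ by $N^{-2L_i}Y_i$. Then
\eqref{tail} gives, for all $I$ and $d$,
\[
\big|\EE^0\big(Y_IK_d(R)\big)\big|
\leq\sum_{|\lambda|=d}(\dim\lambda)^{-2}.
\]
Let $T\geq K$ be large enough for Lemma \ref{zeta}, and put
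\[
z_I(t)=\sum_{d=0}^Tt^d\,\EE^0\big(Y_IK_d(R)\big).
\]
By Lemma \ref{wick}, the coefficient of $t^d$ is $O(N^{-2d})$. So on
the disc $|t|\leq N$ we have $z_I(t)=O(1)$ and
$z_\emptyset(t)=1+O(N^{-1})$, uniformly in $t$.

Let $G(t)$ be the coefficient of $u_1\cdots u_r$ in
$\log\sum_Iu_Iz_I(t)$. It is a fixed polynomial in the quotients
$z_I(t)/z_\emptyset(t)$. Hence it is holomorphic on the disc and
bounded there uniformly in $N$. Its Taylor coefficients up to order
$T$ are $\kappa_0,\dots,\kappa_T$, and Cauchy's estimates give
$G(1)=\sum_{d\leq T}\kappa_d+O(N^{-T-1})$.

On the other hand, \eqref{series} and Lemma \ref{zeta} show that
$\EE(Y_I)=z_I(1)/z_\emptyset(1)+O(N^{-K})$. Therefore
$\kk_r(Y_1,\dots,Y_r)=G(1)+O(N^{-K})$.
\end{proof}

The next formula has the same shape as \eqref{mss}. The relative
cumulants of the Weingarten function are now replaced by the weights
of a matching.

\begin{notation}
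Given $\jj=(j_1,\dots,j_n)$, consider the disjoint union
$[r]\sqcup[n]$. We call the elements of the second set \emph{legs}.
To $i\in[r]$ we attach the word $w_i$, and to the leg $k$ the word
$R^{j_k}$. For $V\subset[r]\sqcup[n]$ let $\kk^0_V$ be the joint
cumulant of the traces of the words attached to $V$, and put
\[
\tilde\kk_V=
\begin{cases}
\kk^0_V-|j_i|&\text{if $V=\{i,k\}$ is an opposite pair of legs,}\\
\kk^0_V&\text{otherwise.}
\end{cases}
\]
When forming joins, we extend a matching of $\jj$ by the singletons of
$[r]$. These are not counted in $\sigma(M)$.
\end{notation}

\begin{proposition}\label{diagrams}
For $N>2d$ we have
\begin{equation}\label{connected}
\kappa_d=\sum_{n\geq0}\ \sum_{|\jj|=d}\
\sum_{\substack{M,B\\M\vee B=1}}
\frac{\omega(M)\,N^{\sigma(M)}}{n!\,|j_1\cdots j_n|}
\prod_{V\in B}\tilde\kk_V ,
\end{equation}
where $M$ runs over the matchings of $\jj$ and $B$ over
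$\cP([r]\sqcup[n])$.
\end{proposition}

\begin{proof}
For $I\subset[r]$ we claim that
\[
\EE^0\big(Y_I\,H_\jj(R)\big)
=\sum_{B\in\cP(I\sqcup[n])}\ \prod_{V\in B}\tilde\kk_V .
\]
Indeed, multiply out the differences $\kk^0_V-|j_i|$ on the right. The
blocks for which the constant is chosen are the pairs of a matching.
By \eqref{moments}, the sum over the partitions of the remaining
elements is the expectation of the product of their traces. This is
the left side, by the definition of $H_\jj$.

Inserting the claim in Lemma \ref{wick}, we get
\[
Z(u,t)=\sum_I\sum_{n\geq0}\frac1{n!}\sum_{\jj,M,B}
u_I\,t^{|\jj|}\,\frac{\omega(M)N^{\sigma(M)}}{|j_1\cdots j_n|}
\prod_{V\in B}\tilde\kk_V ,
\]
with no condition on $M\vee B$. The weight of a triple $(\jj,M,B)$ on
$I\sqcup[n]$ is invariant under renumbering the legs. It is also the
product of the weights of its restrictions to the blocks of $M\vee B$.
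By the exponential formula for labelled structures, $\log Z$ is the
same sum restricted to triples for which $M\vee B$ has exactly one
block. Taking the coefficient of $u_1\cdots u_r\,t^d$ gives
\eqref{connected}.
\end{proof}

\begin{theorem}\label{main}
Let $g\geq2$, let $x_1,\dots,x_m$ be regular, and consider the
conditioned law \eqref{conditioned}. For all words $w_1,\dots,w_r$ we
have
\[
\kk_r\big(\Tr(w_1),\dots,\Tr(w_r)\big)
\in N^{\chm(\bar w_1,\dots,\bar w_r)}\,\cC\ \subset\ N^{2-r}\,\cC .
\]
In particular, this holds for the Atiyah--Bott--Goldman measure and
for the $\SU(N)$ Yang--Mills measure on $\Sigma$.
\end{theorem}

\begin{proof}
By Proposition \ref{truncation} it suffices to show that each of the
finitely many terms of \eqref{connected} lies in $N^{\chm}\cC$. Fix
$\jj,M,B$ with $M\vee B=1$.

For $V\in B$, let $\chi_V$ be the value of $\chm$ on the images in
$\Gamma$ of the words attached to $V$. Legs have trivial image, and we
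represent them by constant loops. An opposite pair of legs thus has
$\chi_V=0$, so the constant $|j_i|$ lies in $N^{\chi_V}\cC$. By Lemma
\ref{free} we conclude that $\tilde\kk_V\in N^{\chi_V}\cC$ for all
$V$. The term therefore lies in $N^\chi\cC$, where
\[
\chi=\sigma(M)+\sum_{V\in B}\chi_V .
\]

If some $\chi_V=-\infty$ there is nothing more to prove. Otherwise
choose for each $V$ a spanning surface $S_V\to\Sigma$ with Euler
characteristic $\chi_V$. For each singleton leg of $M$, close the
corresponding boundary circle by a disc. For each pair of $M$, glue
the two corresponding circles to each other, reversing orientation.
The maps are constant on these circles, so they extend to the glued
oriented surface $S$.

The remaining boundary represents $\bar w_1,\dots,\bar w_r$, and $S$
is connected because $M\vee B=1$. So $S$ is a spanning surface. Since
$\chi(S)=\chi$, we have $N^\chi\cC\subset N^{\chm}\cC$.
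\end{proof}

For $r=1$, equation \eqref{cl} turns this into the estimate
conjectured by Magee.

\begin{corollary}\label{magee}
Let $\phi:\Gamma\to\SU(N)$ be distributed according to the
Atiyah--Bott--Goldman measure. For every $\gamma\in[\Gamma,\Gamma]$,
\[
\EE\big(\Tr\,\phi(\gamma)\big)=O\big(N^{1-2\cl(\gamma)}\big),
\]
and only odd powers of $N$ occur in the asymptotic expansion.
\end{corollary}

For general $r$ we obtain a second order limit distribution in the
sense of \cite{MSS}.

\begin{corollary}\label{gaussian}
In the setting of Theorem \ref{main}, there are numbers $\Phi(w)$ with
$\EE(\Tr(w))=N\Phi(w)+O(N^{-1})$, and $\Phi(w)=0$ unless $\bar w=1$.
The variables $\Tr(w)-N\Phi(w)$ converge jointly, in distribution and
in moments, to a centered Gaussian family. The limit of
$\kk_2(\Tr(w_1),\Tr(w_2))$ vanishes unless $\bar w_1$ is conjugate to
$\bar w_2^{-1}$.
\end{corollary}

\begin{proof}
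We have $\chm(\bar w)\leq-1$ unless $\bar w=1$, and
$\chm(\bar w_1,\bar w_2)\leq-2$ unless there is a spanning annulus. By
Theorem \ref{main}, second cumulants converge and all higher cumulants
tend to zero. The family is closed under complex conjugation, since
$\overline{\Tr(w)}=\Tr(w^{-1})$. So the same holds for the cumulants
of real and imaginary parts, and the method of moments applies.
\end{proof}

For the Yang--Mills measure, $\Phi$ is the master field identified in
\cite{Da2}. The corollary describes the fluctuations around it.

\section{Coefficients of the expansion and the limiting covariance}

In this section $m=0$, so that we deal with the Atiyah--Bott--Goldman
measure. Formula \eqref{connected} contains many cancellations, and we
will control them by passing to coverings of $\Sigma$.

We first recall the result for free groups. For a spanning surface
$f:S\to X$, consider the mapping class group of $S$, with the boundary
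fixed pointwise. Let $\MCG(f)$ be the stabilizer of the relative
homotopy class of $f$. We write $\eu(f)$ for the $L^2$-Euler
characteristic of $\MCG(f)$, when it is defined.

\begin{theorem}[Magee and Puder {\cite[Theorems 1.4 and 1.7]{MP1}}]
\label{mp}
Let the edges of a finite connected graph $X$ carry independent Haar
unitaries, and let $\ell_1,\dots,\ell_r$ be loops in $X$. Then
$\eu(f)$ is a well-defined integer for all $[f]\in\cS(X;\ell)$. For
each value of $\chi(S)$ it is non-zero for only finitely many classes.
For large $N$, the traces of the holonomies satisfy
\[
\kk^0_r\big(\Tr(\ell_1),\dots,\Tr(\ell_r)\big)
=\sum_{[f]\in\cS(X;\ell)}\eu(f)\,N^{\chi(S)} .
\]
\end{theorem}

In \cite{MP1} this is stated for a wedge of circles and for moments,
with surfaces which may be disconnected but have no closed components.
A general graph reduces to a wedge by collapsing a spanning tree. The
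stabilizer for a disconnected surface is the product of the
stabilizers for its components, and $L^2$-Euler characteristics are
multiplicative \cite{Lu}. So \eqref{moments} gives the form above.

The group $\MCG(f)$ does not change if $f$ is composed with a homotopy
equivalence or with the inclusion of a retract. By homotopy lifting,
it also does not change if $f$ is lifted to a covering. Say that
$f:S\to\Sigma$ has \emph{infinite index} if $f_*\pi_1(S)$ has infinite
index in $\Gamma$. Such an $f$ lifts to an open surface which is
homotopy equivalent to a finite graph, so $\eu(f)$ is defined.

We give $\Sigma$ the cell structure with one vertex, $2g$ edges, and
one face attached along $R$. Fix edge loops $\ell_1,\dots,\ell_r$ of
total length $L$, representing non-trivial elements
$\gamma_1,\dots,\gamma_r$ of $\Gamma$.

\begin{definition}
A \emph{marked covering} $\theta=(X,v_1,\dots,v_r)$ is a connected
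covering $X$ of $\Sigma$, with vertices $v_i$ such that the lift of
$\ell_i$ starting at $v_i$ is closed. Marked coverings are taken up to
isomorphism. We write $\theta'\leq\theta$ if there is a map of
coverings $X'\to X$ which respects the marked vertices. This is a
partial order.

The \emph{type} of $[f]\in\cS(\Sigma;\ell)$ is the covering associated
with $f_*\pi_1(S,o_1)$, marked by the images of $o_1,\dots,o_r$ under
the lift of $f$.
\end{definition}

We denote the lifted loops again by $\ell$. By the lifting criterion,
projection identifies $\cS(X;\ell)$ with the set of classes in
$\cS(\Sigma;\ell)$ of type at most $\theta$.

\begin{theorem}\label{coefficients}
Let $\chi_0$ be an integer such that all spanning surfaces of $\ell$
with $\chi(S)=\chi_0$ have infinite index. This is always the case if
$\chi_0\geq2-2g$. Then the coefficient of $N^{\chi_0}$ in the
asymptotic expansion of
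$\kk_r(\Tr\,\phi(\gamma_1),\dots,\Tr\,\phi(\gamma_r))$ is
\[
\sum_\theta\beta(\theta),\qquad\text{where}\qquad
\beta(\theta)=\sum_{\substack{[f]\in\cS(\Sigma;\ell)
\text{ of type }\theta\\ \chi(S)=\chi_0}}\eu(f).
\]
Each of these sums has only finitely many non-zero terms.
\end{theorem}

For the proof we extend Notation \ref{kappa} to complexes with several
faces. Let $(X,v_1,\dots,v_r)$ be a marked covering. Each face $c$ of
$X$ is attached along a lift $R_c$ of $R$, and is determined by the
initial vertex of that lift. Let $Q\subset X$ be a finite connected
subcomplex containing $\ell$. Put independent Haar matrices on its
edges, identify loops with their holonomies, and set
$Y_i=\Tr(\ell_i)$. Define
\[
Z^Q(u,t)=\sum_Iu_I\,\EE^0\Big(Y_I\prod_{c}\sum_{d\geq0}t^dK_d(R_c)\Big),
\]
where $c$ runs over the faces of $Q$. Let $\kappa^Q_d$ be the
coefficient of $u_1\cdots u_r\,t^d$ in $\log Z^Q$. Thus
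$\kappa_d^\Sigma=\kappa_d$.

Applying Lemma \ref{wick} to each face, we see that Proposition
\ref{diagrams} holds for $\kappa_d^Q$ with the same proof. The only
change is that each leg $i$ also carries a face $c_i$ of $Q$, over
which we sum. Its loop is $R_{c_i}^{j_i}$, and two legs are opposite
if $j_i=-j_k$ and $c_i=c_k$.

\begin{definition}
A \emph{decorated surface} of degree $d$ over $Q$ consists of the data
$n,\jj,(c_i),M,B$ of a term of \eqref{connected} for $\kappa_d^Q$,
together with a class $[f_V]$ for each $V\in B$. Here $f_V$ spans the
loops of $V$ in the $1$-skeleton of $Q$. If $V$ consists of two legs
$i,k$ with $j_i=-j_k$, we require that $f_V$ is not an annulus. The
\emph{weight} of the decorated surface is
\[
\frac{\omega(M)}{n!\,|j_1\cdots j_n|}\prod_{V\in B}\eu(f_V).
\]
\end{definition}

A decorated surface can be glued to a spanning surface of $\ell$ in
$Q$. We close each singleton leg $i$ by a disc mapped onto the face
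$c_i$. We identify the two circles of each pair of $M$ by
$z\mapsto\bar z$, which matches their base points. The Euler
characteristic and the type of a decorated surface are those of the
glued surface.

\begin{lemma}\label{decorated}
There are finitely many decorated surfaces over $Q$ of degree $d$,
Euler characteristic $\chi_0$ and non-zero weight. Their total weight
is the coefficient of $N^{\chi_0}$ in $\kappa_d^Q$.
\end{lemma}

\begin{proof}
Consider two legs $i,k$ with $j_i=-j_k$. Since $R$ is not a proper
power in the free group, an annulus in the $1$-skeleton spanning their
loops sends an arc between the base points, up to homotopy, to a lift
of a power of $R$. Such a lift is closed, so there is no annulus if
$c_i\neq c_k$. If $c_i=c_k$, there are $|j_i|$ classes of annuli by
Lemma \ref{annuli}. The proof of that lemma shows that their
stabilizers are trivial, so each has $\eu=1$.

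Thus omitting these annuli from the sum in Theorem \ref{mp} turns
$\kk^0_V$ into $\tilde\kk_V$. We insert the resulting series in
\eqref{connected} and use that the glued surface has Euler
characteristic $\sigma(M)+\sum_V\chi(S_V)$. Finiteness follows from
Theorem \ref{mp}, since each $\chi(S_V)\leq1$.
\end{proof}

On an open covering the series in $t$ terminates. It is essential that
this happens at a degree which does not depend on $Q$, and which
depends on the covering only through its rank.

\begin{lemma}\label{open}
Suppose that $X$ has infinite degree and that $\pi_1(X)$ is generated
by at most $\rho$ elements. Put $d_0=rL(L+\rho)$. Then $Q$ collapses
to a graph, $\kappa^Q_d=0$ for $d>d_0$, and for large $N$
\[
\sum_{d\leq d_0}\kappa_d^Q
=\sum_{[f]\in\cS(Q;\ell)}\eu(f)\,N^{\chi(S)}.
\]
\end{lemma}

\begin{proof}
1) From the dual graph of $X$ delete the edges which cross $\ell$. The
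faces of $X$ fall into finitely many components, which we call
\emph{regions}. At least one region is infinite. Let $W$ be the union
of the closed faces in the finite regions, and let $p$ be the number
of these faces. We claim that $p\leq L+\rho$.

A relative $2$-cycle of $(X,W)$ has finite support and is constant on
each infinite region, so it vanishes. Hence $H_1(W)$ injects into
$H_1(X)$, and $\chi(W)\geq-\rho$. At a vertex of $W$ not lying on
$\ell$, all $4g$ corners belong to $W$. Each face has $4g$ corners, so
$W$ has at most $p+L$ vertices. It has at least $2gp$ edges. Therefore
\[
-\rho\leq\chi(W)\leq L-(2g-2)p,
\]
which proves the claim.

2) The coefficient $z_I(t)$ of $u_I$ in $Z^Q$ is
\begin{equation}\label{labels}
z_I(t)=\sum_{(\lambda_c)}t^{\sum|\lambda_c|}\,
\EE^0\Big(Y_I\prod_c\dim\lambda_c\cdot s_{\lambda_c}(R_c)\Big).
\end{equation}
Give the faces outside $Q$ the trivial representation. Let $e$ be an
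edge of $X$, with the faces $c,c'$ on its two sides, and suppose that
the loops in $I$ traverse it $n_e$ times. As a function of the matrix
on $e$, the integrand is a matrix coefficient of
$\xi\otimes\lambda_c\otimes\overline{\lambda_{c'}}$, where $\xi$ is a
tensor product of $n_e$ standard representations or duals. So in a
non-zero term we have $\lambda_c=\lambda_{c'}$ if $n_e=0$, and in
general $|\lambda_c|$ and $|\lambda_{c'}|$ differ by at most $n_e$.

Every infinite region contains faces outside $Q$, so $\lambda_c$ is
trivial on all infinite regions. Any face can be joined to an infinite
region by a dual path crossing no edge twice, so $|\lambda_c|\leq L$
for all $c$. By 1), $z_I$ is a polynomial of degree at most
$L(L+\rho)$. For $I=\emptyset$ all $\lambda_c$ must be trivial, so
$z_\emptyset=1$. Since $u_i^2=0$, it follows that $\log Z^Q$ is a
polynomial in $t$ of degree at most $d_0$.

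3) It remains to compute $z_I(1)$. If $Q$ has a face, then there is an
edge $e$ between a face $c$ of $Q$ and a face outside $Q$. This edge
occurs once in $R_c$ and in no other face of $Q$. We may therefore use
the holonomy of $R_c$ as a Haar variable in place of the matrix on
$e$. For a polynomial $F$ on $\SU(N)$, Fourier inversion gives
\[
\sum_\lambda\dim\lambda\int F(U)s_\lambda(U)\,dU=F(1).
\]
So at $t=1$ the sum over $\lambda_c$ in \eqref{labels} sets $R_c=1$.
This leaves the same expression for the complex obtained by removing
$e$ and $c$, with the loops pushed across $c$.

Repeating the step, we collapse $Q$ to a graph. By the argument in 2),
all sums along the way are finite. Thus the $z_I(1)$ are the Haar
moments of the pushed loops in a graph which is a deformation retract
of $Q$. The sum $\sum_d\kappa^Q_d$ is their cumulant, and Theorem
\ref{mp} completes the proof.
\end{proof}

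The last step is an inversion over the poset of marked coverings.
Inversion over posets of subgroups was introduced into the study of
word measures by Puder and Parzanchevski \cite{PP}.

\begin{proof}[Proof of Theorem \ref{coefficients}]
Since the $\gamma_i$ are non-trivial, we may assume $\chi_0\leq0$. A
spanning surface with $\chi(S)=\chi_0$ has a free fundamental group of
rank $\rho=1-\chi_0$. A subgroup of finite index in $\Gamma$ needs at
least $2g$ generators. This shows that the hypothesis holds for
$\chi_0\geq2-2g$.

Let $\Theta$ be the poset of marked coverings of infinite degree whose
fundamental group is generated by at most $\rho$ elements. By
hypothesis it contains the types of all spanning surfaces with
$\chi(S)=\chi_0$. For $\theta\in\Theta$, let $\alpha_d(\theta)$ be the
total weight of the decorated surfaces over $\Sigma$ of degree $d$,
Euler characteristic $\chi_0$ and type $\theta$. By Lemma
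\ref{decorated}, $\alpha_d$ has finite support. By Proposition
\ref{truncation}, the coefficient that we seek is
\begin{equation}\label{seek}
\sum_{d\leq T}\sum_{\theta\in\Theta}\alpha_d(\theta)
\qquad\text{for all large }T.
\end{equation}

Fix $\theta=(X,v_1,\dots,v_r)\in\Theta$ and $T\geq d_0$. Consider the
finitely many decorated surfaces over $\Sigma$ of degree at most $T$,
Euler characteristic $\chi_0$, non-zero weight, and type at most
$\theta$. Their glued surfaces lift to $X$. Choose a finite connected
subcomplex of $X$ which contains $\ell$, these lifts, and a generating
set of $\pi_1(X)$. Add to it its relatively compact complementary
components, and call the result $Q$. No complementary component of a
regular neighbourhood of $Q$ is a disc, so $\pi_1(Q)$ injects into
$\pi_1(X)$. As $Q$ collapses to a graph, the inclusion $Q\subset X$ is
a homotopy equivalence.

The lift of a glued surface determines a vertex, and hence a face
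$c_i$, for each leg. Paired legs get the same face, because their base
points are identified. The lift also determines a lift of each piece
$f_V$. So each of our decorated surfaces lifts to a decorated surface
over $Q$. The lifted decorated surface is unique, because the glued
surface is connected, the vertices $v_i$ are prescribed, and the
$1$-skeleton of $Q$ is a retract of that of $X$. Lifting does not
change the groups $\MCG(f_V)$, so it preserves weights. Conversely,
every decorated surface over $Q$ projects to one over $\Sigma$ with
the same weight and with type at most $\theta$. By Lemma
\ref{decorated} we conclude that, for $d\leq T$,
\[
\sum_{\theta'\leq\theta}\alpha_d(\theta')
=\text{coefficient of $N^{\chi_0}$ in }\kappa_d^Q .
\]

Now apply Lemma \ref{open}, and recall that $\cS(Q;\ell)=\cS(X;\ell)$
consists of the classes of type at most $\theta$. Since $T$ was
arbitrary, we obtain for every $\theta\in\Theta$
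\[
\sum_{\theta'\leq\theta}\alpha_d(\theta')=0\quad(d>d_0),\qquad
\sum_{\theta'\leq\theta}\ \sum_{d\leq d_0}\alpha_d(\theta')
=\sum_{\theta'\leq\theta}\beta(\theta').
\]
By Theorem \ref{mp}, the last sum involves only finitely many classes
with $\eu(f)\neq0$.

Suppose that a function on a poset has finite support below each
element, and that its sum over $\{\theta'\leq\theta\}$ vanishes for
every $\theta$. Then the function is zero, as one sees at a minimal
element of its support. Hence $\alpha_d=0$ for $d>d_0$, and
$\beta=\sum_{d\leq d_0}\alpha_d$. In particular $\beta$ has finite
support, and \eqref{seek} equals $\sum_\theta\beta(\theta)$.
\end{proof}

In many cases the leading coefficient is simply a count.

\begin{corollary}\label{count}
Suppose that $\chm=\chm(\gamma_1,\dots,\gamma_r)$ is finite and that
all spanning surfaces with $\chi(S)=\chm$ are $\pi_1$-injective. Then
they form a finite number $c$ of classes, and
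\[
\kk_r\big(\Tr\,\phi(\gamma_1),\dots,\Tr\,\phi(\gamma_r)\big)
=c\,N^{\chm}+O(N^{\chm-2}).
\]
In particular, if $\cl(\gamma)=1$, then
$\EE(\Tr\,\phi(\gamma))=c/N+O(N^{-3})$, where $c\geq1$ is the number
of classes of one-holed tori spanning $\gamma$.
\end{corollary}

\begin{proof}
A $\pi_1$-injective $f$ has free image, and so has infinite index. An
element of $\MCG(f)$ fixes the homotopy class of every path between
base points, and is therefore trivial; this observation is from
\cite{MP1}. Hence $\eu(f)=1$, and Theorems \ref{main} and
\ref{coefficients} give the first claim.

The image in $\Gamma$ of a one-holed torus with non-trivial boundary
is a non-abelian subgroup with two generators. It is thus free of rank
two. Free groups of finite rank are Hopfian, so the map is
$\pi_1$-injective.
\end{proof}

We can now state the theorem of Diaconis and Shahshahani for surface
groups.

\begin{theorem}\label{clt}
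Let $\phi:\Gamma\to\SU(N)$ be distributed according to the
Atiyah--Bott--Goldman measure. Let $\delta_1,\dots,\delta_p$ be
non-trivial elements of $\Gamma$ which are not proper powers, such
that $\delta_i$ is not conjugate to $\delta_j^{\pm1}$ for $i\neq j$.
Then, as $N\to\infty$, the variables
\[
\frac1{\sqrt k}\,\Tr\,\phi(\delta_i^k)\qquad(1\leq i\leq p,\ k\geq1)
\]
converge jointly, in distribution and in moments, to independent
standard complex Gaussians. More precisely, for non-zero integers
$k,k'$,
\[
\kk_2\big(\Tr\,\phi(\delta_i^k),\Tr\,\phi(\delta_j^{k'})\big)=
\begin{cases}
|k|+O(N^{-2})&\text{if $i=j$ and $k'=-k$,}\\
O(N^{-2})&\text{otherwise.}
\end{cases}
\]
\end{theorem}

\begin{proof}
Each non-trivial element of $\Gamma$ lies in a unique maximal cyclic
subgroup and is not conjugate to its inverse. So $\delta_i^k$ is
conjugate to $\delta_j^{-k'}$ only if $i=j$ and $k'=-k$. In that case
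Lemma \ref{annuli} gives $|k|$ classes of annuli. They are
$\pi_1$-injective because $\Gamma$ is torsion-free, so Corollary
\ref{count} applies. In all other cases $\chm\leq-2$, and Theorem
\ref{main} applies. By Corollary \ref{gaussian} the limit is a
centered Gaussian family, and these covariances identify it.
\end{proof}

\begin{remark}
Theorem \ref{coefficients} does not cover powers of $N$ at which
spanning surfaces of finite index occur. By Proposition
\ref{truncation} and Lemma \ref{decorated}, the coefficients of such
powers are still finite sums of weights of decorated surfaces. We do
not know whether $\eu(f)$ is defined when $f$ has finite index, nor
whether the formula of Theorem \ref{coefficients} then persists. The
bound in Theorem \ref{main}, and with it Corollary \ref{magee}, is
subject to no such restriction.
\end{remark}

\end{document}
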